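\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem*{thm*}{Theorem}
\newtheorem*{Prob*}{Problem}
\numberwithin{equation}{section}

\begin{document}

\title[The pointwise nilpotent Roth theorem]{The pointwise nilpotent Roth theorem and an application to double recurrence without commutativity}
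\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that whenever two probability preserving transformations $T$ and $S$ generate a nilpotent group, of any step, the averages $\frac1N\sum_{n<N}f(T^nx)g(S^nx)$ converge for almost every $x$. This is the Furstenberg--Bergelson--Leibman conjecture for two functions and linear iterates. The number of fluctuations of the averages obeys a polynomial bound that depends only on the step.

It follows that almost every point of a set returns to it under both transformations with positive natural density, and that a finitely generated solvable group satisfies the pointwise double ergodic theorem exactly when it is virtually nilpotent.
\end{abstract}

\maketitle

\section{Introduction}

Let $T$ and $S$ be invertible measure preserving transformations of a probability space $(X,\B,\mu)$. The \textbf{double averages} of $f,g:X\to\R$ are
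\[
\A_N(f,g)(x):=\frac1N\sum_{n=0}^{N-1}f(T^nx)\,g(S^nx).
\]
Conze and Lesigne \cite{CL} proved that they converge in $L^2$ for bounded functions and commuting transformations. Bergelson and Leibman removed commutativity in their nilpotent Roth theorem.

\begin{thm*}\cite{BL02}
If $T$ and $S$ generate a nilpotent group, then $\A_N(f,g)$ converges in $L^2(\mu)$ for all $f,g\in L^\infty(\mu)$.
\end{thm*}

Walsh \cite{W} extended this to any number of functions and to polynomial iterates. Little survives beyond the nilpotent setting. Convergence fails for solvable groups of exponential growth \cite{BL04}. It also fails if one assumes only that $T$ and $S$ have zero entropy, as shown by Austin \cite{A}, by Huang, Shao and Ye \cite{HSY} and by Ryzhikov \cite{R}. Kosloff and Sanadhya \cite{KS} gave zero entropy counterexamples for every pair of polynomial iterates of degree at least two. This answered a question of Frantzikinakis and Host, who had proved $L^2$ convergence for the iterates $n,p(n)$ when $\deg p\ge2$ and $T$ has zero entropy \cite{FH}.

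Within the nilpotent setting, the main remaining question is whether the averages converge along almost every orbit. The Furstenberg--Bergelson--Leibman conjecture says that they do.

\begin{Prob*}\cite[Section 5.5]{BL02}
Let $T_1,\dots,T_d$ generate a nilpotent group, let $p_{ij}$ be integer polynomials and let $f_1,\dots,f_k\in L^\infty(\mu)$. Do the averages
\[
\frac1N\sum_{n=0}^{N-1}\prod_{j=1}^kf_j\big(T_1^{p_{1j}(n)}\cdots T_d^{p_{dj}(n)}x\big)
\]
converge for almost every $x$?
\end{Prob*}

Recent accounts of the problem are in \cite{M} and \cite{KKS}. Bourgain \cite{B} proved that $\A_N(f,g)$ converges almost everywhere when $T$ and $S$ are powers of one transformation. Krause, Mirek and Tao \cite{KMT} treated the iterates $n,p(n)$ of one transformation, and Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW} treated commuting transformations along polynomials of distinct degrees. A preprint of OpenAI \cite{O} covers the iterates $n,2n,\dots,kn$ of a mixing transformation, using a companion result for three powers of an arbitrary one. For groups that are not abelian, Ionescu, Magyar, Mirek and Szarek \cite{IMMS} settled the case of one function and step two. As far as we know, the case of two functions was open even when $T$ and $S$ generate the Heisenberg group. We prove the pointwise form of the Bergelson--Leibman theorem in every step.

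\begin{thm}\label{thm:main}
Suppose that $T$ and $S$ generate a nilpotent group. If $f\in L^p(\mu)$ and $g\in L^q(\mu)$, where $1\le p,q\le\infty$ and $\frac1p+\frac1q\le1$, then $\A_N(f,g)(x)$ converges for $\mu$-almost every $x$.
\end{thm}

The proof is quantitative and does not use norm convergence. A sequence $(y_N)$ has $k$ \textbf{$\eps$-fluctuations} if there are indices $N_1<N_1'\le N_2<\dots\le N_k<N_k'$ with $|y_{N_i}-y_{N_i'}|>\eps$ for each $i$.

\begin{thm}\label{thm:fluct}
For every $s\ge1$ there is a constant $C$ with the following property. If $T$ and $S$ generate a nilpotent group of step at most $s$, if $f,g:X\to[-1,1]$ are measurable and if $0<\eps\le\frac12$, then
\[
\mu\big(x:\ (\A_N(f,g)(x))_{N\ge1}\text{ has more than }\eps^{-C}\ \eps\text{-fluctuations}\big)\le\eps .
\]
\end{thm}

Double recurrence can fail for non-commuting transformations of zero entropy \cite{KS,KS2}. In the nilpotent case we obtain it at almost every point, with a frequency.

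\begin{cor}\label{cor:rec}
Suppose that $T$ and $S$ generate a nilpotent group, and let $A\in\B$. For almost every $x\in A$, the set $\{n\ge1:T^nx\in A,\ S^nx\in A\}$ has a natural density, and this density is positive.
\end{cor}

Among solvable groups the hypothesis of Theorem \ref{thm:main} is optimal up to finite index.

\begin{cor}\label{cor:solv}
A finitely generated solvable group $\Gamma$ is virtually nilpotent if and only if $\A_N(f,g)$ converges almost everywhere for every probability preserving action of $\Gamma$, all $T,S\in\Gamma$ and all bounded $f,g$.
\end{cor}

Our argument does not reach three functions or nonlinear iterates. Nor does it settle the pointwise form of the Frantzikinakis--Host theorem, which is conjectured in \cite{FH}.

We view a double average as the inner product of two vectors, one attached to the $T$-orbit of $x$ and one to its $S$-orbit. The difficulty is that the Hilbert space changes with $N$. We approximate all these vectors by ridge regression on a common, greedily chosen dictionary. The normal equations then express the average as a sum of inner products of \emph{coefficient} vectors. These lie in one fixed Hilbert space and jump as rarely as a martingale. In the tail of the sum, the coefficient vectors of nearby orbits are almost orthogonal on average. Without commutativity, however, a $T$-orbit may meet only a vanishing proportion of the nearby $S$-orbits. We prove an expansion property of this sparse incidence graph and deduce from it a maximal inequality over all scales.

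Several ingredients have familiar sources. These are ridge regression \cite{HK}, greedy energy decrement \cite{FK}, the counting of jumps by stopping times \cite{Lep} and Calder\'on's transference \cite{C}. Appendix \ref{app} uses the device that Manners calls stashing \cite{Ma}, and an equidistribution estimate of the kind used in \cite{KKL}. For commuting transformations, monotone energies were used in \cite{DKST} to bound the variation in norm. We also recall that energies of Gram matrices appear in OpenAI's 2026 work on the triangular Hilbert transform, the continuous counterpart of the commuting case. We use no result of that work, and we claim no priority for commuting $T$ and $S$.

\subsubsection*{Notation}
The step $s$ is fixed throughout. The positive constants $c,C$, and the constants implicit in $\lesssim$, $\asymp$ and $O(\cdot)$, depend only on $s$. All Hilbert spaces are real. For finite $I\subset\Z$, the space $L^2(I)$ carries the normalized counting measure, and its norm is $\|\cdot\|_I$.

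\section{Construction of the coefficient fields}\label{sec:construction}

\subsection{Dyadic averages on the free nilpotent group}
Let $G$ be the free nilpotent group of step $s$ on two generators $a,b$, with lower central series $G=G_1\supset G_2\supset\cdots$. We write $|x|$ for word length and use the right-invariant metric $|xy^{-1}|$. By the Bass--Guivarc'h theorem \cite{Ba,Gu}, a ball of radius $r$ has $\asymp(1+r)^D$ points, where
\[
D:=\sum_{i=1}^s i\cdot\operatorname{rank}(G_i/G_{i+1}).
\]
The \textbf{height} is the homomorphism $\sigma:G\to\Z$ with $\sigma(a)=\sigma(b)=1$. For $x\in G$ and $j\ge0$, let $I_j(x)$ be the dyadic interval $\Z\cap[m2^j,(m+1)2^j)$ that contains $\sigma(x)$, and put
\[
\alpha_j(x):=\{a^nx:\sigma(x)+n\in I_j(x)\},\qquad
\beta_j(x):=\{b^nx:\sigma(x)+n\in I_j(x)\}.
\]
These are the \textbf{segments} of scale $j$ over $I_j(x)$, of type $a$ and type $b$ respectively. The type is part of the data, even at scale $0$, and inclusions between segments always refer to segments of one type. A segment of positive scale is the parent of two children. The sequences $(\alpha_j(x))_j$ and $(\beta_j(x))_j$ are called \textbf{chains}.

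Let $f,g:G\to[-1,1]$. A segment $\ell$ over $I$ has exactly one point at each height in $I$. Reading off $f$ along a segment of type $a$, or $g$ along a segment of type $b$, thus gives a function $u_\ell\in L^2(I)$. The dyadic averages are
\[
\DD_j(x):=\ip{u_{\alpha_j(x)}}{u_{\beta_j(x)}}=2^{-j}\sum_{n:\,\sigma(x)+n\in I_j(x)}f(a^nx)g(b^nx).
\]
For $J\ge0$, set
\[
\Omega:=\{a^ty:\ 0\le t<2^J,\ \sigma(y)=0,\ |y|\le2^J\}.
\]
Theorem \ref{thm:fluct} will be deduced from the following finite statement.

\begin{thm}\label{thm:dyadic}
Let $J\ge0$, $f,g:G\to[-1,1]$ and $0<\eps\le\frac12$. For all but at most $\eps|\Omega|$ points $x\in\Omega$, the sequence $(\DD_j(x))_{0\le j\le J}$ has fewer than $\eps^{-C}$ $\eps$-fluctuations.
\end{thm}

Fix $J,f,g$. Let $\cS$ consist of the segments of scale $J$ that meet $\Omega$, together with all their subsegments. The total length of the members of $\cS$ of a given scale does not depend on the scale, and we denote it by $\Lambda$. Every $x$ with $|x|\le2^{J-1}$ equals $a^ty$ with $|t|\le 2^{J-1}$, $\sigma(y)=0$ and $|y|\le2^J$. Also, every member of $\cS$ lies in the ball of radius $3\cdot2^J$ about the identity. Hence
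\[
|\Omega|\asymp\Lambda\asymp2^{JD}.
\]

For two segments over the same interval of scale $j$, let $d(\ell,\ell')$ be $2^{-j}$ times the distance between their lowest points. A \textbf{cell} is a set of segments over one interval with $d$-diameter at most $1$. Write $V_j:=2^{j(D-1)}$. We need two geometric facts.
\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} If $\ell$ and $\ell'$ meet, then $d(\ell,\ell')\le2$. If $\hat\ell\supset\ell$ and $\hat\ell'\supset\ell'$ lie over a common interval, then $d(\hat\ell,\hat\ell')\le d(\ell,\ell')+2$.
\item\label{G2} For $R\ge1$, a set of segments of scale $j$ and diameter at most $R$ has $O(R^DV_j)$ members and is a union of $O(R^D)$ cells.
\end{enumerate}
The first is the triangle inequality. For the second, the segments of each type are disjoint, have $2^j$ points each, and lie in a ball of radius $(R+1)2^j$. To obtain the cells, take a maximal subfamily with mutual distances greater than $\frac12$. The balls of radius $2^{j-2}$ about the lowest points of its members are disjoint, so it has $O(R^D)$ members.

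A \textbf{field} is a finitely supported map $\xi$ from segments to a Hilbert space. It is \textbf{$\theta$-diffuse} if, for every cell $\cC$ of every scale $j$ and every unit vector $\zeta$,
\[
\sum_{\ell\in\cC}\ip{\xi(\ell)}{\zeta}^2\le\theta V_j .
\]
This definition also makes sense when the Hilbert space depends on the interval. The only further property of $G$ that we use is the following expansion estimate. It is proved in Appendix \ref{app}.

\begin{prop}\label{prop:expansion}
There is $c_0\in(0,1]$, depending only on $s$, with the following property. Let $\xi,\eta$ be fields with values in the unit ball of a Hilbert space, each supported on at most $n$ segments over an interval $I$ of scale $j$. If one of them is $\theta$-diffuse, then
\[
\sum_{x:\,\sigma(x)\in I}\ip{\xi(\alpha_j(x))}{\eta(\beta_j(x))}^2\lesssim\theta^{c_0}\,2^jn .
\]
\end{prop}

\subsection{Atoms and ridge regression}
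An \textbf{atom} is a triple $k=(\ell_k,m_k,r_k)$, where $\ell_k\in\cS$ lies over an interval $I_k$, the level $m_k$ is a positive integer, and $r_k\in L^2(I_k)$ is a unit vector. The atom is \textbf{available} to every segment $\ell\in\cS$, of either type, whose interval is contained in $I_k$. For such $\ell$ and an integer $l\ge0$, define the weight
\[
w_k^l(\ell):=2^{l-m_k}\big(1+2^{-l}d(\hat\ell,\ell_k)\big)^{-D-1},
\]
where $\hat\ell$ is the segment over $I_k$ that contains $\ell$. The weight is unchanged when $\ell$ is replaced by a subsegment. Moreover, using \ref{G1},
\begin{equation}\label{eq:weights}
2\le\frac{w^{l+1}_k(\ell)}{w^l_k(\ell)}\le2^{D+2},\qquad
\frac{w_k^l(\ell')}{w_k^l(\ell)}=1+O(2^{-l})\quad\text{if }d(\ell,\ell')\le2 .
\end{equation}

Let $\cK$ be a finite list of atoms and let $\ell\in\cS$ lie over $I$. For $z\in\R^{\cK}$ supported on the atoms available to $\ell$, put
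\[
Q^l_\ell(z):=\Big\|u_\ell-\sum_kz_kr_k\Big\|_I^2+\sum_k\frac{z_k^2}{w_k^l(\ell)} .
\]
Here and below, sums over $k$ run over the available atoms. Let $z^l(\ell)$ be the unique minimizer and $E^l(\ell)$ the minimum. Define
\[
p^l(\ell):=\sum_kz_k^l(\ell)\,r_k|_I,\qquad
\rho^l(\ell):=u_\ell-p^l(\ell),\qquad
\psi^l_k(\ell):=\frac{z^l_k(\ell)}{\sqrt{w^l_k(\ell)}},
\]
with $\psi_k^l(\ell)=0$ when $k$ is not available. The \textbf{coefficient field} $\psi^l$ takes values in the Euclidean space $\R^{\cK}$, which is the same at every scale. Comparison with $z=0$ gives
\[
\|\rho^l(\ell)\|_I^2+\|\psi^l(\ell)\|^2=E^l(\ell)\le1 .
\]
The normal equations read $\ip{\rho^l(\ell)}{r_k}=z_k^l(\ell)/w_k^l(\ell)$. Thus, for $\ell,\ell'$ over the same interval and any levels $l,l'$,
\begin{equation}\label{eq:key}
\ip{\rho^l(\ell)}{p^{l'}(\ell')}=\sum_k\Big(\frac{w_k^{l'}(\ell')}{w_k^l(\ell)}\Big)^{1/2}\psi^l_k(\ell)\,\psi^{l'}_k(\ell').
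\end{equation}

\begin{lemma}\label{lem:energy}
If $\ell\in\cS$ is partitioned into subsegments $\ell_i$, then
\[
\sum_i|\ell_i|\,\|\psi^l(\ell_i)-\psi^l(\ell)\|^2\le|\ell|E^l(\ell)-\sum_i|\ell_i|E^l(\ell_i).
\]
\end{lemma}

\begin{proof}
Let $z=z^l(\ell)$. Each atom available to $\ell$ is available to $\ell_i$ with the same weight, so $\sum_i|\ell_i|Q^l_{\ell_i}(z)=|\ell|E^l(\ell)$. Expanding the quadratic $Q^l_{\ell_i}$ about its minimizer gives
$Q^l_{\ell_i}(z)\ge E^l(\ell_i)+\|\psi^l(\ell)-\psi^l(\ell_i)\|^2$.
\end{proof}

\begin{prop}\label{prop:atoms}
For any integers $1\le L<L'$ there is a finite list $\cK$ of atoms such that
\begin{enumerate}[label=(\alph*)]
\item $\rho^l$ is $2^{-l/2}$-diffuse for every $L\le l\le L'$;
\item $\sum_{k\in\cK}2^{-m_k}|\ell_k|^D\lesssim2^{-L/2}\Lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
Start with no atoms and treat the scales $j=J,J-1,\dots,0$ in turn. Suppose that there are a level $l\in[L,L']$, a cell $\cC\subset\cS$ over an interval $I$ of the current scale $j$, and a unit vector $r\in L^2(I)$ with
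\[
\sum_{\ell\in\cC}\ip{\rho^l(\ell)}{r}^2>2^{-l/2}V_j .
\]
Choose $\ell_0\in\cC$, add the atom $(\ell_0,l,r)$ and recompute all the minimizers. When no such choice exists, pass to the next scale.

For each $l$, consider the sum of $|\ell|E^l(\ell)$ over the segments of the current scale. It starts at a value at most $\Lambda$. It does not increase when an atom is added, nor, by Lemma \ref{lem:energy}, when we pass to the next scale.

The atom $(\ell_0,l,r)$ has weight $w\ge2^{-D-1}$ at level $l$ for each $\ell\in\cC$. Optimizing its coefficient alone lowers $Q^l_\ell$ by $\frac w{1+w}\ip{\rho^l(\ell)}{r}^2$. So the sum at level $l$ drops by at least $c\,2^{-l/2}2^{jD}$. The process therefore ends, and
\[
\sum_{k:\,m_k=l}|\ell_k|^D\lesssim2^{l/2}\Lambda .
\]
This gives (b). Part (a) holds at each scale when we leave it, and later atoms are not available at that scale.
\end{proof}

From now on $\cK$ is given by Proposition \ref{prop:atoms}. For $l,l'\in[L,L']$ with $|l-l'|\le1$, define
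\[
\psi_k^{l,l'}(\ell):=\big(w_k^{l'}(\ell)/w_k^l(\ell)\big)^{1/2}\,\psi^{l'}_k(\ell),
\]
again with value $0$ when $k$ is not available. In particular $\psi^{l,l}=\psi^l$.

\begin{lemma}\label{lem:psi}
The field $\psi^{l,l'}$ is $O(2^{-l/4})$-diffuse. Whenever $d(\ell,\ell')\le2$,
\begin{equation}\label{eq:fixed}
\ip{\rho^l(\ell)}{p^{l'}(\ell')}=\ip{\psi^l(\ell)}{\psi^{l,l'}(\ell')}+O(2^{-l}).
\end{equation}
\end{lemma}

\begin{proof}
Equation \eqref{eq:fixed} follows from \eqref{eq:weights}, \eqref{eq:key} and the Cauchy--Schwarz inequality. Let $\cC\subset\cS$ be a cell of scale $j$. Since $\|p^l(\ell')\|\le2$, equation \eqref{eq:fixed}, Proposition \ref{prop:atoms}(a) and \ref{G2} give
\[
\sum_{\ell,\ell'\in\cC}\ip{\psi^l(\ell)}{\psi^l(\ell')}^2\lesssim2^{-l/2}V_j^2 .
\]
The left side is the squared Hilbert--Schmidt norm of $\sum_{\ell\in\cC}\psi^l(\ell)\otimes\psi^l(\ell)$. This operator therefore has norm $O(2^{-l/4}V_j)$, which proves the claim for $l'=l$. In general, \eqref{eq:weights} shows that on $\cC$ we have $\psi^{l,l'}=M\psi^{l'}+O(2^{-l})$, where $M$ is a diagonal matrix of norm $O(1)$ that is constant on the cell. The claim follows.
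\end{proof}

\section{Proof of Theorem \ref{thm:dyadic}}

\subsection{A maximal inequality for diffuse fields}
Let $\xi$ be a field on $\cS$ with values in a single Hilbert space, and let $0<\eps\le1$. We define \textbf{stopping segments} from the top down. Every member of $\cS$ of scale $J$ is stopping. A smaller segment $\ell$ is stopping if $\|\xi(\ell)-\xi(\ell^+)\|>\eps$, where $\ell^+$ is the smallest stopping segment that strictly contains it.

The \textbf{rank} of a segment is the number of stopping segments that contain it. Along a chain, the segments of a given rank are consecutive, and the values of $\xi$ on them differ by at most $2\eps$. For $x\in\Omega$, let $R_\eps(\xi,x)$ be the sum of the ranks of $\alpha_0(x)$ and $\beta_0(x)$.

\begin{lemma}\label{lem:jumps}
Suppose that for each of the two types there is a level $l$ such that $\|\xi(\ell')-\xi(\ell)\|\le\|\psi^l(\ell')-\psi^l(\ell)\|$ for all $\ell'\subset\ell$ of that type. Then
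\[
\sum_{x\in\Omega}R_\eps(\xi,x)\le2\eps^{-2}\Lambda .
\]
\end{lemma}

\begin{proof}
The stopping segments of rank $r$, together with the segments of scale $0$ and rank less than $r$, partition the segments of scale $J$. The partition for $r+1$ refines the one for $r$. By Lemma \ref{lem:energy}, this refinement lowers $\sum|\ell|E^l(\ell)$ by at least $\eps^2$ times the total length of the stopping segments of rank $r+1$. So all the stopping segments have total length at most $(1+\eps^{-2})\Lambda$, and this length bounds the sum in question.
\end{proof}

\begin{prop}\label{prop:maximal}
Put $c_1=c_0^2/2$. Suppose that $\xi$ is $\theta$-diffuse and $\|\xi\|\le1$, and let $R\ge1$. The number of $x\in\Omega$ with
\[
R_\eps(\xi,x)\le R\quad\text{and}\quad\max_{0\le j\le J}\big|\ip{\xi(\alpha_j(x))}{\xi(\beta_j(x))}\big|>5\eps
\]
is $O(R^2\eps^{-2}\theta^{c_1}\Lambda)$.
\end{prop}

We cannot afford to use Proposition \ref{prop:expansion} at every scale. Instead we let the discarded values of $\xi$ accumulate until they occupy a proportion $\tau$ of a cell, and then treat them together.

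\begin{proof}
We may assume $\theta<1$. Put $\tau=\theta^{c_0/2}$. Fix two ranks $r_a,r_b\le R$, and call a segment \emph{live} if it has type $a$ and rank $r_a$, or type $b$ and rank $r_b$. Call $x\in\Omega$ \emph{bad} if, for some $j$, both $\alpha_j(x)$ and $\beta_j(x)$ are live and $|\ip{\xi(\alpha_j(x))}{\xi(\beta_j(x))}|>5\eps$. It suffices to show that there are $O(\eps^{-2}\theta^{c_1}\Lambda)$ bad points.

An \emph{exit} is a segment that is not live but has a live parent, or a live segment of scale $0$. A chain that has a live segment has exactly one exit.

Treat the scales from $J$ down to $0$. The \emph{candidates} at scale $k$ are the exits of that scale and the children of the segments left pending at scale $k+1$. As long as there is a cell consisting of more than $\tau V_k$ remaining candidates, remove it and call it a \emph{cluster}. The candidates that are left are \emph{pending}. Since $\tau V_0<1$, nothing is pending at scale $0$. Thus a chain has exactly one clustered segment if it has a live segment, and none otherwise. In particular, the clustered segments have total length at most $\Lambda$.

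For a segment $\ell$ contained in a live segment, let $\xi^*(\ell)$ be the value of $\xi$ on the smallest live segment containing $\ell$. Let $\xi^\circ$ equal $\xi^*$ on live segments and exits, and vanish elsewhere. Let $\chi$ be the indicator function of the children of pending segments. The members of a cell have distinct parents, and these form a set of diameter at most $3$. So \ref{G2} shows that $\xi^\circ$ is $O(\theta)$-diffuse and that the scalar field $\chi$ is $O(\tau)$-diffuse.

Let $x$ be bad at scale $j$. The clustered segments of its two chains have scales at most $j$, and we let $k$ be the larger of these scales. By symmetry, suppose that $\alpha_k(x)$ is clustered. The segment $\beta_k(x)$ lies between a live segment and a clustered one. It is therefore live, an exit, or the child of a pending segment. In the first two cases, $\xi^*(\alpha_k(x))$ and $\xi^\circ(\beta_k(x))$ are within $2\eps$ of $\xi(\alpha_j(x))$ and $\xi(\beta_j(x))$ respectively. Consequently
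\begin{equation}\label{eq:cases}
\big|\ip{\xi^*(\alpha_k(x))}{\xi^\circ(\beta_k(x))}\big|>\eps\qquad\text{or}\qquad\chi(\beta_k(x))=1 .
\end{equation}

Now fix a cluster $\cC$ of scale $k$, with $n>\tau V_k$ members. Let $\cC'$ be the set of segments of scale $k$ that meet a member of $\cC$. It has diameter at most $5$. So it has $O(V_k)=O(n/\tau)$ members, and $\chi$ is nonzero on $O(\tau V_k)=O(n)$ of them.

Apply Proposition \ref{prop:expansion} first to $\xi^*1_{\cC}$ and $\xi^\circ1_{\cC'}$, and then to $1_{\cC}$ and $\chi1_{\cC'}$. The number of $x$ with $\alpha_k(x)\in\cC$ that satisfy \eqref{eq:cases} is
\[
\lesssim\big(\eps^{-2}\theta^{c_0}\tau^{-1}+\tau^{c_0}\big)2^kn\lesssim\eps^{-2}\theta^{c_1}2^kn .
\]
The same holds with the types exchanged. The sum of $2^kn$ over all clusters is at most $\Lambda$, which completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:dyadic}}
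Let $L\ge1$, and choose $L'>L$ with $2^{-L'/2}V_J\le2^{-L}$. We omit $x$ from the notation and put
\[
P^l_j:=\ip{\rho^l(\alpha_j)}{\rho^l(\beta_j)} .
\]
For any two levels,
\begin{equation}\label{eq:telescope}
P^l_j-P^{l'}_j=\ip{\rho^l(\alpha_j)}{p^{l'}(\beta_j)-p^l(\beta_j)}+\ip{\rho^{l'}(\beta_j)}{p^{l'}(\alpha_j)-p^l(\alpha_j)} .
\end{equation}
We split the average as
\[
\DD_j=(\DD_j-P^0_j)+(P^0_j-P^L_j)+P^L_j .
\]
For most $x$, the outer terms are small at all scales and the middle term has few fluctuations.

\smallskip
\emph{The first term.} We have $|\DD_j-P^0_j|\le\|p^0(\alpha_j)\|+\|p^0(\beta_j)\|$. For $\ell$ over $I$, the Cauchy--Schwarz inequality and $\|\psi^0(\ell)\|\le1$ give
\[
\|p^0(\ell)\|_I^2\le Z(\ell):=\sum_kw_k^0(\ell)\|r_k\|_I^2 .
\]
The number $Z(\ell)$ is at most the mean of $Z$ over the subsegments of $\ell$ of scale $0$. By \ref{G2} and Proposition \ref{prop:atoms}(b), the sum of $Z$ over all members of $\cS$ of scale $0$ is
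\[
\sum_{k\in\cK}2^{-m_k}|\ell_k|\sum_{\ell\in\cS\text{ over }I_k}(1+d(\ell,\ell_k))^{-D-1}
\lesssim\sum_{k\in\cK}2^{-m_k}|\ell_k|^D\lesssim2^{-L/2}\Lambda .
\]
Apply the weak type dyadic maximal inequality on each segment of scale $J$, with threshold $2^{-L/4}$. For all but $O(2^{-L/4}\Lambda)$ points, it gives
\[
\max_j|\DD_j-P^0_j|\le2\cdot2^{-L/8}.
\]

\emph{The second term.} By \eqref{eq:key} and \eqref{eq:telescope}, $P^0_j-P^L_j$ is a sum of four expressions
\[
\pm\sum_k\omega_k(x)\,\psi^l_k(\alpha_j)\,\psi_k^{l'}(\beta_j),\qquad l,l'\in\{0,L\}.
\]
Here $|\omega_k(x)|\lesssim2^{(D+2)L}$ by \eqref{eq:weights}. The factor $\omega_k(x)$ does not depend on $j$, because the weight of an available atom is constant along each chain.

Put $\eta=2^{-(D+3)L}$. By Lemma \ref{lem:jumps}, all but $O(2^{-L}\Lambda)$ points satisfy
\[
R_\eta(\psi^0,x)+R_\eta(\psi^L,x)\le2^L\eta^{-2}=2^{(2D+7)L}.
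\]
For these points, the scales of the stopping segments cut $\{0,\dots,J\}$ into at most $2^{(2D+7)L}$ intervals. On each interval, the four coefficient vectors vary by at most $2\eta$, so $P^0_j-P^L_j$ varies by $O(2^{-L})$.

\smallskip
\emph{The third term.} Proposition \ref{prop:atoms}(a), applied to cells with one member, gives $|P_j^{L'}|\le2^{-L}$. It remains to bound the differences between consecutive levels in $[L,L']$.

By \eqref{eq:fixed} and \eqref{eq:telescope}, each such difference is a sum of four terms of the form
\[
\pm4^{D+2}\ip{\xi(\alpha_j)}{\xi(\beta_j)}+O(2^{-l}).
\]
Here $l$ and $l'$ are among the two levels concerned, and $\xi$ equals $2^{-D-2}\psi^l$ on segments of one type and $2^{-D-2}\psi^{l,l'}$ on segments of the other. By \eqref{eq:weights} and the constancy of the weights along chains, $\xi$ is bounded by $1$ and satisfies the hypothesis of Lemma \ref{lem:jumps}. By Lemma \ref{lem:psi} it is $O(2^{-l/4})$-diffuse.

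Let $\lambda=c_1/36$. Use Lemma \ref{lem:jumps} and Proposition \ref{prop:maximal} with threshold $2^{-\lambda l}$ and $R=2^{3\lambda l}$. The number of points at which $\max_j|\ip{\xi(\alpha_j)}{\xi(\beta_j)}|>5\cdot2^{-\lambda l}$ is
\[
\lesssim\big(2^{-\lambda l}+2^{8\lambda l-c_1l/4}\big)\Lambda\lesssim2^{-\lambda l}\Lambda .
\]
Summing over the levels, we get $\max_j|P_j^L|\lesssim2^{-\lambda L}$ for all but $O(2^{-\lambda L}\Lambda)$ points.

\smallskip
Since $\lambda\le\frac18$ and $\Lambda\asymp|\Omega|$, the three estimates combine as follows. For all but $C2^{-\lambda L}|\Omega|$ points, the scales split into at most $2^{(2D+7)L}$ intervals, and on each of them $\DD_j$ varies by at most $C2^{-\lambda L}$. Take the least $L\ge1$ with $C2^{-\lambda L}\le\eps$. Every $\eps$-fluctuation then crosses a boundary between intervals, and distinct fluctuations cross distinct boundaries. \qed

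\section{Convergence of the double ergodic averages}

\subsection{From dyadic to Ces\`aro averages}
Let $(y_n)_{n\in\Z}$ be a sequence in $[-1,1]$, and set
\[
A_N:=\frac1N\sum_{n=0}^{N-1}y_n,\qquad
\Phi_j(t):=2^{-j}\sum_{n=-t}^{2^j-t-1}y_n\quad(0\le t\le2^j).
\]
For an integer $0\le\omega<2^J$ and $j\le J$, write $\Delta_j(\omega):=\Phi_j(\omega\bmod2^j)$.

\begin{lemma}\label{lem:cesaro}
Let $\eps=2^{-h}$ with $h$ a positive integer, and let $K\ge1$. Suppose that for more than half of the values of $\omega$, the sequence $(\Delta_j(\omega))_{j\le J}$ has fewer than $K$ $\eps$-fluctuations. Then the number of $48\eps$-fluctuations of $(A_N)_{N\le2^J}$ is $O(K\eps^{-4})$.
\end{lemma}

\begin{proof}
We first prove an implication. Let $|A|\le1$ and $2^{j-1}<N\le2^j$ with $j\ge h$. Then
\begin{equation}\label{eq:reduce}
|\Phi_i(t)-A|\le5\eps\ \text{ for all }j-h<i\le j\text{ and all }t
\quad\Longrightarrow\quad|A_N-A|\le24\eps .
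\end{equation}
Define $Y:\Z\to\R$ by $Y(0)=0$ and $Y(t+1)-Y(t)=y_t-A$. If $2^{i-1}<|t|\le2^i$, then moving $t$ across the origin by $2^i$ makes $|t|<2^{i-1}$. By hypothesis, this changes $Y(t)$ by at most $5\eps2^i$. Starting from $t=N$, repeat this until $|t|\le2^{j-h}$. Since $|Y(t)|\le2|t|$, we obtain $|Y(N)|\le10\eps2^j+2\eps2^j\le24\eps N$, which proves \eqref{eq:reduce}.

Now suppose that $N<N'$ and $|A_N-A_{N'}|>48\eps$. Let $j=\lceil\log_2N\rceil$ and $j'=\lceil\log_2N'\rceil$, and assume that the \emph{window} $[j-2h,j'+h]$ lies in $[0,J]$. One of $A_N,A_{N'}$ differs from $A:=\Phi_{j'+h}(0)$ by more than $24\eps$. So \eqref{eq:reduce} gives $i\in(j-h,j']$ and $t$ with $|\Phi_i(t)-A|>5\eps$.

Prescribing the binary digits of $\omega$ in positions $i-h,\dots,i-1$ ensures that $|\Delta_i(\omega)-\Phi_i(t)|\le2\eps$. Prescribing those in positions $j',\dots,j'+h-1$ ensures that $|\Delta_{j'+h}(\omega)-A|\le2\eps$. Thus there is an event of probability $\eps^2$, determined by the digits in the window, on which $\Delta$ has an $\eps$-fluctuation inside the window.

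Every $48\eps$-fluctuation has $N'>(1+24\eps)N$, because $|A_N-A_{N'}|\le2(N'-N)/N'$. Hence only $O(h/\eps)$ of the windows fail to lie in $[0,J]$. By keeping one in every $O(h/\eps)$ of the others, we make the windows disjoint and the events independent.

If at least $8K\eps^{-2}$ windows remain, Chebyshev's inequality shows that at least $K$ of the events occur with probability at least $\frac12$. This contradicts the hypothesis. The number of fluctuations is therefore $O(Kh\eps^{-3})$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:fluct}}

\begin{proof}[Proof of Theorem \ref{thm:fluct}]
After removing an invariant null set, the assignment $a\mapsto T$, $b\mapsto S$ extends to an action of $G$ on $X$. Let $\eps=2^{-h}$, and let $K=\eps^{-C}$ be as in Theorem \ref{thm:dyadic}. Denote by $\Delta_j(x,\omega)$ the averages $\Delta_j(\omega)$ of the sequence $y_n=f(T^nx)g(S^nx)$.

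For each $x\in X$, apply Theorem \ref{thm:dyadic} to the functions $v\mapsto f(vx)$ and $v\mapsto g(vx)$ on $G$. Their dyadic averages at $v\in\Omega$ are $\Delta_j(vx,\sigma(v))$. The action preserves $\mu$, and $\sigma$ takes each value in $[0,2^J)$ equally often on $\Omega$. Integrating in $x$, we find that $(\Delta_j(x,\omega))_{j\le J}$ has $K$ or more $\eps$-fluctuations with probability at most $\eps$ in $(x,\omega)$.

So Lemma \ref{lem:cesaro} applies to every $x$ outside a set of measure at most $2\eps$. Let $J\to\infty$. Outside a set of measure at most $2\eps$, the sequence $(\A_N(f,g)(x))_{N\ge1}$ has $O(\eps^{-C-4})$ fluctuations of size greater than $48\eps$. Rescaling $\eps$ and enlarging $C$ gives the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A bounded divergent sequence has arbitrarily many $\eps$-fluctuations for all small $\eps$. Hence Theorem \ref{thm:fluct} gives almost everywhere convergence for bounded functions.

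In general we may assume $\frac1p+\frac1q=1$. Let $f_M,g_M$ be the truncations at height $M$, and let $\E_T,\E_S$ be the conditional expectations on the invariant $\sigma$-algebras of $T$ and $S$. By H\"older's inequality and Birkhoff's theorem, $\limsup_N|\A_N(f,g)-\A_N(f_M,g_M)|$ is almost everywhere at most
\[
(\E_T|f-f_M|^p)^{1/p}(\E_S|g|^q)^{1/q}+(\E_T|f|^p)^{1/p}(\E_S|g-g_M|^q)^{1/q},
\]
with the supremum norm used for an infinite exponent. This tends to $0$ almost everywhere as $M\to\infty$.
\end{proof}

\subsection{Proofs of Corollaries \ref{cor:rec} and \ref{cor:solv}}

\begin{proof}[Proof of Corollary \ref{cor:rec}]
The density exists by Theorem \ref{thm:main}. Let $B$ be the set of points of $A$ at which it is zero. Then
\[
\frac1N\sum_{n=0}^{N-1}\mu(B\cap T^{-n}B\cap S^{-n}B)\le\int_B\A_N(1_A,1_A)\,d\mu\longrightarrow0 .
\]
Leibman's nilpotent multiple recurrence theorem \cite{Lei} says that the left side has positive lower limit whenever $\mu(B)>0$. Hence $\mu(B)=0$.
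\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:solv}]
If $\Gamma$ is virtually nilpotent, then $T^r$ and $S^r$ generate a nilpotent group for some $r\ge1$. The average $\A_{rN}(f,g)$ is the mean, over $0\le i<r$, of the double averages of $f\circ T^i$ and $g\circ S^i$ for the pair $T^r,S^r$. It therefore converges almost everywhere, and boundedness gives convergence along all $N$.

If $\Gamma$ is not virtually nilpotent, it has exponential growth by the Milnor--Wolf theorem \cite{Mi,Wo}. By \cite{BL04}, it then has a probability preserving action, and elements $T,S$, for which some double averages of bounded functions diverge in $L^2$. By dominated convergence, these averages cannot converge almost everywhere.
\end{proof}

\appendix
\section{Proof of Proposition \ref{prop:expansion}}\label{app}

Let $N=2^j$ and $H=\ker\sigma$. Put $H_1=H$ and $H_i=G_i$ for $i\ge2$. The quotient $H_1/H_2$ is generated by $e:=b^{-1}a$. Since $a$ and $e$ generate $G$, the free abelian group $H_i/H_{i+1}$ is generated by the \textbf{brackets}
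\[
[\dots[[e,x_2],x_3],\dots,x_i],\qquad x_2,\dots,x_i\in\{a,e\},
\]
where $[x,y]=x^{-1}y^{-1}xy$. Its rank $n_i$ satisfies $\sum_iin_i=D-1$.

A \textbf{word} is a random element of $H$ of length $O(N)$. Primes denote independent copies. For an orthogonal representation $U$ of $H$ and a word $w$, we abbreviate $\E\,U(w)$ to $U(w)$. The basic word is $\gamma=\gamma(t):=b^{-t}a^t$, with $t$ uniform in $\{0,\dots,N-1\}$. A word $w$ is \textbf{controlling} if
\[
\|U(\gamma)F\|^C\le C\|U(w)F\|
\]
for every orthogonal representation $U$ and every vector $F$ with $\|F\|\le1$.

A random variable $W$ is \textbf{$M$-spread} if $\mathbb P(W\in A)\le C(|A|/M)^c$ for all finite sets $A$. A random integer has \textbf{size $M$} if it is $M$-spread and is $O(M)$ in absolute value. Each construction below is used a bounded number of times, so all constants depend only on $s$.

\begin{lemma}\label{lem:word}
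There is a controlling word that is $N^{D-1}$-spread.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:expansion}]
By the symmetry between $a$ and $b$, we may assume that $\xi$ is the diffuse field. We may also assume $\theta\le1$ and, after a right translation, $I=\{0,\dots,N-1\}$. Identify the segments of each type with their lowest points, which range over $H$. At height $t$, the segment $y$ of type $a$ meets the segment $\gamma(t)y$ of type $b$.

Let $F(y)=n^{-1/2}\xi(y)\otimes\xi(y)$ on segments of type $a$, and define $\widetilde F$ in the same way from $\eta$ on segments of type $b$. Both have $\ell^2$ norm at most $1$. Let $U$ act by left translation. The sum to be estimated equals
\[
Nn\ip{U(\gamma)F}{\widetilde F}\le Nn\|U(\gamma)F\| .
\]
Consider
\[
\phi(h):=\ip{U(h)F}{F}=\frac1n\sum_{y\in H}\ip{\xi(h^{-1}y)}{\xi(y)}^2\in[0,1].
\]
Diffuseness and \ref{G2} give $\sum_{|h|\le CN}\phi(h)\lesssim\theta N^{D-1}$. Thus $\phi$ exceeds $\sqrt\theta$ at only $O(\sqrt\theta N^{D-1})$ points of this ball. Take $w$ from Lemma \ref{lem:word}. Then $w'^{-1}w$ is also $N^{D-1}$-spread, so
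\[
\|U(\gamma)F\|^{2C}\lesssim\|U(w)F\|^2=\E\,\phi(w'^{-1}w)\lesssim\sqrt\theta+\theta^{c/2}. \qedhere
\]
\end{proof}

The proof of Lemma \ref{lem:word} rests on two claims.

\begin{claim}\label{clm:spread}
\begin{enumerate}[label=(\alph*)]
\item Suppose that a function $\pi(W)$ of $W$ is $M$-spread and measurable with respect to a $\sigma$-algebra $\mathcal F$. Suppose also that, conditionally on $\mathcal F$, the variable $W$ is $M'$-spread with uniform constants. Then $W$ is $MM'$-spread.
\item Let $M=N^i$ with $1\le i\le s$. If $X_1,X_2$ have size $N$, if $Y_1,Y_2$ have size $M$, and if all four are independent, then $X_1Y_1+X_2Y_2$ has size $NM$.
\end{enumerate}
\end{claim}

\begin{proof}
(a) Given $A$, put $\kappa=|A|/(MM')$. At most $\sqrt\kappa M$ fibres of $\pi$ contain more than $\sqrt\kappa M'$ points of $A$. Use the first hypothesis for these fibres and the second for the others.

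(b) By (a), the vector $(X_1,X_2,Y_1,Y_2)$ is $N^2M^2$-spread. Let $A\subset\Z$ be nonempty, with $\kappa:=|A|/(NM)\le1$. It suffices to show that $x_1y_1+x_2y_2\in A$ has $O(\kappa^cN^2M^2)$ solutions with $x_1,x_2=O(N)$ and $y_1,y_2=O(M)$.

Put $\nu=\kappa^{1/3}$. There are $O((\nu+N^{-1})N^2)$ pairs $(x_1,x_2)$ with $|x_1|\le\nu N$ or $\gcd(x_1,x_2)>\nu^{-1}$. These are acceptable because $N^{-1}\le\kappa^{1/(i+1)}$. For any other pair, the value of $x_1y_1+x_2y_2$ determines $y_2$ modulo an integer at least $\nu^2N$, and $y_2$ then determines $y_1$. These pairs contribute $O(N^2|A|M/(\nu^2N))=O(\nu N^2M^2)$ solutions.
\end{proof}

\begin{claim}\label{clm:rules}
\begin{enumerate}[label=(\alph*)]
\item If $w(X,Y)$ is controlling, where $X$ and $Y$ are independent, then so is $w(X',Y)^{-1}w(X,Y)$.
\item Given boundedly many controlling words, there is a controlling product of independent words that has them among its factors.
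\item If $w$ is controlling, then so is $q^{-1}w'^{-1}wq$. Here $q$ is independent of $w,w'$, and is either $\gamma'^{-1}\gamma$, or $a^\tau$ with $\tau$ uniform in $\{0,\dots,N-1\}$.
\end{enumerate}
\end{claim}

\begin{proof}
(a) By convexity,
\[
\|U(w)F\|^2\le\E_Y\|\E_XU(w(X,Y))F\|^2=\ip{U\big(w(X',Y)^{-1}w(X,Y)\big)F}{F}.
\]

(b) Put $\Pi=U(\gamma)^*U(\gamma)=U(\gamma'^{-1}\gamma)$, and let $\delta=\|U(\gamma)F\|$. Then $\|\Pi F\|\ge\delta^2$ and
\[
\|U(\gamma)\Pi F\|\ge\ip{U(\gamma)\Pi F}{U(\gamma)F}=\|\Pi F\|^2\ge\delta^4 .
\]
So if $w$ is controlling, then $\|U(w)\Pi F\|\gtrsim\delta^C$. This says that $w\gamma'^{-1}\gamma$ is controlling. Moreover, the vector $F_1=U(w)^*U(w)\Pi F$ has norm at most $1$, and
\[
\|U(\gamma)F_1\|\ge\ip{U(\gamma)F_1}{U(\gamma)F}=\|U(w)\Pi F\|^2\gtrsim\delta^{2C}.
\]
Repeat this with $F_1$ and the next word. The product of the independent blocks $w'^{-1}w\gamma'^{-1}\gamma$ obtained in this way is controlling.

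(c) For $q=\gamma'^{-1}\gamma$, apply (a) to the controlling word $wq$, resampling $w$.

For $q=a^\tau$, let $U_\tau(h)=U(a^{-\tau}ha^\tau)$. The identity $\gamma(t+\tau)=\gamma(\tau)\cdot a^{-\tau}\gamma(t)a^\tau$ gives
\[
\|U_\tau(\gamma)F\|=\|\E_tU(\gamma(t+\tau))F\|\ge\delta-2\tau/N .
\]
This is at least $\delta/2$ for a proportion at least $\delta/4$ of the values of $\tau$. Apply the controlling property of $w$ to the corresponding representations $U_\tau$. We obtain
\[
\ip{U(q^{-1}w'^{-1}wq)F}{F}=\E_\tau\|U_\tau(w)F\|^2\gtrsim\delta^C . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:word}]
We first show, by induction on $i$, that each bracket $v\in H_i/H_{i+1}$ has a controlling word $w_v$ with values in $H_i$ and class $Z_vv$, where $Z_v$ has size $N^i$. For $v=e$, take $w_e=\gamma$.

Suppose that $w_v$ is given and $i<s$, and let $x\in\{a,e\}$. Take $q=a^\tau$ if $x=a$, and $q=\gamma'^{-1}\gamma$ if $x=e$. The class of $q$ in $G/G_2$ is $X_0x$, where $X_0$ has size $N$. The word $z=w_v'^{-1}w_v$ has class $Yv$, where $Y=Z_v-Z_v'$ has size $N^i$.

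By Claim \ref{clm:rules}(c), the word $q^{-1}zq=z[z,q]$ is controlling. Resampling $q$ by Claim \ref{clm:rules}(a), we see that $[z,q']^{-1}[z,q]$ is controlling. It lies in $H_{i+1}$ and has class $XY[v,x]$, where $X=X_0-X_0'$ has size $N$ and is independent of $Y$.

By Claim \ref{clm:rules}(b), two independent copies of this word occur as factors of a controlling product. Apply Claim \ref{clm:rules}(a) to this product, resampling only these two factors. They are central modulo $H_{i+2}$, so the resulting word lies in $H_{i+1}$ and has class
\[
(X_1Y_1+X_2Y_2-X_1'Y_1'-X_2'Y_2')\,[v,x].
\]
The coefficient has size $N^{i+1}$ by Claim \ref{clm:spread}(b). This completes the induction.

For each $i$, choose $n_i$ linearly independent brackets of length $i$. By Claim \ref{clm:rules}(b), there is a controlling product $w$ of independent words that has all the corresponding $w_v$ among its factors. Let $\mathcal F_i$ be generated by all the factors except the chosen $w_v$ with $v$ of length at least $i$.

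The coset $wH_{i+1}$ is $\mathcal F_{i+1}$-measurable. Conditionally on $\mathcal F_i$, it is a fixed coset translated by $\sum_vZ_vv$, where $v$ runs over the chosen brackets of length $i$. By their linear independence and Claim \ref{clm:spread}(a), it is conditionally $N^{in_i}$-spread.

Descending induction on $i$, again using Claim \ref{clm:spread}(a), shows that $w$ is $N^{in_i+\dots+sn_s}$-spread conditionally on $\mathcal F_i$. For $i=1$ the exponent is $D-1$.
\end{proof}

\end{document}
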